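\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{THE INTERSECTION PROBLEM FOR $K$-SPECTRAL SETS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{von Neumann inequality, $K$-spectral set, functional calculi, harmonic measure, martingales}

\begin{abstract}
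Let $X_1$ and $X_2$ be $K$-spectral sets for a Hilbert space operator $T$. We prove that if their complements have $n<\infty$ components in total, then every rational function $f$ with poles off $X_1\cap X_2$ satisfies
$$\|f(T)\|\le \kappa_nK^3\sup_{X_1\cap X_2}|f|,$$
where $\kappa_n$ depends only on $n$. No boundary regularity is assumed, and the same holds for complete $K$-spectral sets. We then show that two infinitely connected sets can be complete $(1+\varepsilon)$-spectral for a compact operator while their intersection is not $K$-spectral for any $K$. This solves the intersection problem for $K$-spectral sets.
\end{abstract}
\maketitle

\section{INTRODUCTION}

Let $T$ be a bounded operator on a Hilbert space $H$. A closed subset $X$ of the Riemann sphere $\Ch$ is \emph{$K$-spectral} for $T$ if $\sigma(T)\subset X$ and
\begin{equation}\label{def}
\|f(T)\|\le K\sup_X\|f\|
\end{equation}
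for all rational functions $f$ with poles off $X$. It is \emph{complete $K$-spectral} if \eqref{def} also holds for matrix-valued $f$ of every size. When $K=1$, the letter $K$ is omitted. In this language, von Neumann's inequality \cite{vN} says that the closed unit disk is spectral for every contraction.

Much of what is known beyond the disk concerns intersections of spectral sets. The basic example is the annulus $\{r\le|z|\le1\}$, which Shields \cite{Sh} showed to be $K$-spectral, for some $K$, whenever $\|T\|\le1$ and $\|rT^{-1}\|\le1$. Under the stronger condition $r^2T^{-1}(T^{-1})^*+TT^*\le r^2+1$, Tsikalas \cite{Ts1} obtained the sharp constant $\sqrt2$ (see also \cite{BY}). Under Shields' conditions the sharp constant is now known to be $2$. The lower bound is in \cite{Ts2}, the upper bound is due to Jin \cite{Jin} and to Lorist and Schwenninger \cite{LS}, and the complete version is due to Putinar and Tsikalas \cite{PT}, who build on \cite{OAI}. For $n$ spectral disks of the sphere, Badea, Beckermann and Crouzeix \cite{BBC} proved a complete bound that depends only on $n$.

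Behind these results lies a general question, recorded as open in \cite{BBC}:
\begin{center}
\emph{Is the intersection of two $K$-spectral sets for $T$ always $K'$-spectral for some $K'$?}
\end{center}
Douglas and Paulsen \cite{DP} gave a positive answer for sets with disjoint boundaries, and further cases were treated by Stampfli \cite{St} and Lewis \cite{Le}. The closest result to ours is that of Dritschel, Est\'evez and Yakubovich \cite[Theorem 1]{DEY}. It covers sets bounded by finitely many Ahlfors regular curves that meet transversally, with a constant $K'$ that depends on the sets.

We show that the answer is positive for all finitely connected sets, with a constant independent of their shape, and that it is negative in general. The positive result is proved in Section \ref{S4}.

\begin{theorem}\label{A}
For every $n\ge1$ there is a constant $\kappa_n$ with the following property. Let $X_1,\dots,X_r\subset\Ch$ be closed sets whose complements have $n$ components in total. If each $X_j$ is $K$-spectral for $T$, then $X_1\cap\dots\cap X_r$ is $\kappa_nK^3$-spectral for $T$. If each $X_j$ is complete $K$-spectral, then the intersection is complete $\kappa_nK^3$-spectral.
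\end{theorem}

\noindent A spectral set with connected complement is automatically a complete spectral set \cite[Chapter 4]{Pa}. So any two such sets intersect in a complete $\kappa_2$-spectral set, even if the intersection has infinitely many components. The counterexample is constructed in Section \ref{S6}.

\begin{theorem}\label{B}
For every $\varepsilon>0$ there are a compact operator $T$ and compact sets $X_+,X_-\subset\C$, with $\partial X_+\cap\partial X_-=\{0\}$, such that $X_+$ is a complete spectral set for $T$, $X_-$ is a complete $(1+\varepsilon)$-spectral set for $T$, and $X_+\cap X_-$ is not $K$-spectral for $T$ for any $K$.
\end{theorem}

\noindent Thus the theorem of Douglas and Paulsen fails once the boundaries are allowed a single common point. Theorem \ref{A} also yields an extension theorem for analytic curves in the polydisk.

\begin{theorem}\label{C}
Let $\Omega_1,\dots,\Omega_n\subsetneq\C$ be simply connected domains with Riemann maps $\varphi_j:\Omega_j\to\DD$ and nonempty intersection $\Omega$. For every $f\in H^\infty(\Omega)$ there is $F\in H^\infty(\DD^n)$ such that
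$$f=F(\varphi_1,\dots,\varphi_n)\ \text{ on }\Omega,\qquad \|F\|_\infty\le\kappa_n\|f\|_\infty.$$
\end{theorem}

\section{PRELIMINARIES}

Throughout, $C$ denotes an absolute constant and $C_n$ a constant depending only on $n$; both may change from line to line. We write $dA$ for area measure and $D(a,r)$ for an open disk.

A closed superset of a (complete) $K$-spectral set is again one, and both notions are invariant under M\"obius maps with pole off $\sigma(T)$. By Runge's theorem, \eqref{def} extends to functions holomorphic near $X$, with $f(T)$ given by the Riesz--Dunford calculus. By Paulsen's theorem \cite[Chapter 9]{Pa}, if $X$ is complete $K$-spectral for $T$, then it is a complete spectral set for some $STS^{-1}$ with $\|S\|\|S^{-1}\|\le K$.

We need three facts from function theory. The first is Beurling's estimate (\cite{Be}; see also \cite[Theorem III.67]{Tsu}).

\begin{lemma}\label{beurling}
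Let $u:\DD\to[0,1]$ be continuous and subharmonic, and let $J\subset(0,1)$ be a finite union of intervals. If $u$ has a zero on the circle $|z|=t$ for every $t\in J$, then $u(0)\le C\exp\big(-\frac12\int_Jdt/t\big)$.
\end{lemma}

For the other two, let $D\subset\Ch$ be a union of finitely many disjoint Jordan domains. Bourgain \cite{Bo} proved that every bounded operator from $H^\infty(\DD)$ to a Hilbert space is $2$-summing. Wojtaszczyk \cite{Wo} proved that $H^\infty(\DD)$ is isomorphic to the $\ell^\infty$-sum of countably many copies of itself, and $H^\infty(D)$ is contractively complemented in that sum. Together these give the following.

\begin{lemma}\label{bourgain}
If $V$ is a bounded operator from $H^\infty(D)$ to a Hilbert space and $g_1,\dots,g_m\in H^\infty(D)$, then $\sum_a\|Vg_a\|^2\le C\|V\|^2\sup_D\sum_a|g_a|^2$.
\end{lemma}

Let $G_D$ be the Green function of $D$. It is zero for points in different components, and is normalized by $G_\DD(0,z)=-\log|z|$. The functions in the next lemma are those of Jones \cite{Jo}.

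\begin{lemma}\label{jones}
Let $m$ be an absolutely continuous positive measure on $D$ such that $\int G_D(z,\zeta)\,dm(\zeta)\le1/2$ for all $z\in D$. There are $k_\zeta\in H^\infty(D)$, $\zeta\in D$, with $k_\zeta(z)$ jointly continuous, such that
\begin{equation}\label{k1}
k_\zeta(\zeta)=1,\qquad |k_\zeta|\le 2e,\qquad \int|k_\zeta(z)|^2\,dm(\zeta)\le e^2\quad(z\in D).
\end{equation}
If some compact subset of $D$ is $K$-spectral for $T$, then for all $x\in H$
\begin{equation}\label{k2}
\int\big(\|k_\zeta(T)x\|^2+\|k_\zeta(T)^*x\|^2\big)\,dm(\zeta)\le CK^2\|x\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Set $k_\zeta=0$ off the component containing $\zeta$, and identify that component conformally with $\DD$. Since $1-t^2\le-2\log t$, the hypothesis gives
$$\int\frac{(1-|z|^2)(1-|w|^2)}{|1-\bar wz|^2}\,dm(w)\le1\qquad(z\in\DD).$$
Define
$$v_\zeta(z)=\int_{|w|\ge|\zeta|}\frac{1+\bar wz}{1-\bar wz}(1-|w|^2)\,dm(w),\qquad
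k_\zeta(z)=\frac{1-|\zeta|^2}{1-\bar\zeta z}\,e^{(v_\zeta(\zeta)-v_\zeta(z))/2}.$$
For $|w|\ge|\zeta|$ we have $1-|w\zeta|^2\le2(1-|\zeta|^2)$, so $\re v_\zeta(\zeta)\le2$. Fix $z$ and put $d\nu(w)=(1-|w|^2)^2|1-\bar wz|^{-2}dm(w)$. Then $\re v_\zeta(z)\ge\nu\{|w|\ge|\zeta|\}$. Hence $|k_\zeta|\le2e$ and
$$\int|k_\zeta(z)|^2\,dm(\zeta)\le e^2\int e^{-\nu\{|w|\ge|\zeta|\}}\,d\nu(\zeta)\le e^2\int_0^\infty e^{-t}\,dt=e^2.$$

For $\rho<1$, the dilates $k_\zeta(\rho\,\cdot)$ depend norm continuously on $\zeta$. Apply Lemma \ref{bourgain} to Riemann sums over compact sets of $\zeta$, first with $Vg=g(T)x$ and then with $Vg=g(T)^*x$, regarded as a vector in the conjugate Hilbert space. This gives \eqref{k2} for the dilates. Fatou's lemma lets us take $\rho\to1$.
\end{proof}

\section{THE HARMONIC MEASURES $h_j$}\label{S3}

Let $E_1,\dots,E_n$ be closures of domains in $\Ch$, each bounded by finitely many disjoint $C^\infty$ Jordan curves in $\C$. Assume that $\infty$ is an interior point of $E_1$, that different boundaries $\partial E_j$ meet transversally, and that no point lies on three of them. Let $\Sigma$ be the finite set of points lying on two boundaries, and put
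$$\Omega_j=\Ch\setminus E_j,\qquad\Omega=\Omega_1\cap\dots\cap\Omega_n,\qquad\Gamma_j=\partial\Omega\cap E_j.$$
Since $E_j$ is connected, $\Omega_j$ is a finite union of disjoint Jordan domains. The set $\Omega$, which we assume nonempty, is bounded and has piecewise smooth boundary. For $\zeta\in\Omega$ let $d(\zeta)=\dist(\zeta,\partial\Omega)$. Let $r_j(\zeta)=|\phi'(0)|$, where $\phi$ maps $\DD$ conformally onto a component of $\Omega_j$ and $\phi(0)=\zeta$.

Let $h_j$ be the harmonic measure of $\Gamma_j$ in $\Omega$, defined on each component separately. Write $h=(h_1,\dots,h_n)$ and $|\nabla h|^2=\sum_l|\nabla h_l|^2$. We have $\sum_jh_j=1$, and $h$ is smooth on $\overline\Omega\setminus\Sigma$. Near a corner $|\nabla h|=O(1/\dist(\cdot,\Sigma))$, so $\nabla h$ is integrable. We extend $h_j$ by zero to $\Omega_j\setminus\Omega$. It is then continuous and subharmonic on $\Omega_j$, and it tends to $0$ or to $1$ at each point of $\partial\Omega_j\setminus\Sigma$.

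Smoothness and transversality will only be used to justify integrations by parts. None of our constants depends on them.

\begin{lemma}\label{carleson}
The measure $dm_j=h_j^2|\nabla h|^2dA$ on $\Omega$ satisfies $\int G_{\Omega_j}(z,\zeta)\,dm_j(\zeta)\le16\pi$ for all $z\in\Omega_j$.
\end{lemma}

\begin{proof}
On $\Omega$,
$$\Delta(h_j^2h_l^2)=2h_j^2|\nabla h_l|^2+2h_l^2|\nabla h_j|^2+8h_jh_l\nabla h_j\cdot\nabla h_l\ge h_j^2|\nabla h_l|^2-14h_l^2|\nabla h_j|^2.$$
Since $\sum_lh_l^2\le1$, the function $v=h_j^2(7+\sum_lh_l^2)$ satisfies $0\le v\le8$ and $\Delta v\ge h_j^2|\nabla h|^2$. Its extension by zero is continuous and subharmonic on $\Omega_j$. The Riesz decomposition gives $\frac1{2\pi}\int G_{\Omega_j}(z,\cdot)\,\Delta v\le8$.
\end{proof}

A \emph{neck} is a subset of $\Omega$ that is a M\"obius image of $\{1<|w|<3\}$, and each of whose two complementary disks meets $\bigcup_jE_j$. If there is a neck, then each $E_j$ lies in one of these two disks.

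\begin{lemma}\label{radius}
If there is no neck, then $r_j(\zeta)\le C_nd(\zeta)$ whenever $h_j(\zeta)\ge1/(4n)$.
\end{lemma}

\begin{proof}
Take $\phi$ as in the definition of $r_j(\zeta)$. The function $|\phi^{-1}|$, extended by $1$ off $\phi(\DD)$, is continuous on $\Ch$. It therefore maps $\bigcup_iE_i$ onto a union $J$ of $n$ closed intervals, possibly degenerate, and $1\in J$. Let $s=\min J>0$.

We claim that every gap $(t,t')$ of $J$ in $[s,1]$ has $t'<24t$. Otherwise $\phi$ maps $\{t<|z|<24t\}$ into $\Omega$. Choose a M\"obius map $\psi$ that sends a point of $E_j$ to $\infty$ and satisfies $\psi\circ\phi(z)=z+O(z^2)$. By Koebe's theorems, $|\psi\circ\phi|\le t/(1-t)^2<2t$ on $t\overline\DD$, while $\psi\circ\phi(24t\DD)\supset6t\DD$. Since $t\in J$, the set $\psi^{-1}\{2t<|w|<6t\}$ is a neck. This proves the claim.

It follows that $\int_Jdt/t\ge\log(1/s)-n\log24$. The function $h_j\circ\phi$ has a zero on $|z|=t$ for each $t\in J\cap(0,1)$, so Lemma \ref{beurling} gives $1/(4n)\le C(24^ns)^{1/2}$. Finally, $\phi(s\DD)\subset\Omega\subset\C$, and the one-quarter theorem yields $d(\zeta)\ge s\,r_j(\zeta)/4$.
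\end{proof}

For $i\ne j$, put $W_{ij}=\{\zeta\in\Omega:h_i(\zeta),h_j(\zeta)\ge1/(4n)\}$. The next lemma is a local version of the estimate in Wolff's proof of the corona theorem \cite[Chapter VIII]{Ga}. What matters for us is that its right side involves $F$ only on $W_{ij}$.

\begin{lemma}\label{wolff}
Let $i\ne j$, and let $a\in C^\infty(\R^n)$ be supported in $\{t_i,t_j\ge1/(2n)\}$. There is a constant $C_a$, depending only on $a$ and $n$, such that for every $F\in H^\infty(\Omega)$ and every $l$,
$$\Big|\int_\Omega F\,a(h)\,\db h_l\,dA\Big|\le C_a\int_{W_{ij}}|F|\,|\nabla h|^2\,r_j\,dA.$$
\end{lemma}

\begin{proof}
It suffices to treat the parts of the two integrals that lie in one component $\phi(\DD)$ of $\Omega_j$. Replace $h$ by $h\circ\phi$, $F$ by $(F\circ\phi)\phi'$, $r_j$ by $1-|z|^2$ and $W_{ij}$ by its preimage $W$. Neither side changes, so we may work in $\DD$. The new $F$ is still bounded, because $\Omega$ is bounded and $\phi$ is smooth up to $\TT$. Denote the integral on the right by $I$.

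Fix a smooth $b:\R^n\to[0,1]$ that equals $1$ on $\{t_i,t_j\ge1/(2n)\}$ and is supported in $\{t_i,t_j\ge1/(4n)\}$. Put $B=b(h)$ and $\Psi=Fa(h)\db h_l$. Both vanish where $h_j<1/(4n)$, so their extensions by zero are smooth on $\DD$. Also, $\Psi$ is integrable. At all but finitely many points of $\TT$, either $h_j$ or $h_i$ tends to $0$, so $B$ vanishes nearby.

We have $|\nabla|F||=|F'|$ and $\Delta|F|=|F'|^2/|F|$ in the sense of distributions, the quotient being read as $0$ where $F$ vanishes identically. Since $h$ is harmonic, $|\nabla B|^2+|\Delta B^2|\le C_n|\nabla h|^21_W$. Therefore
$$\Delta(B^2|F|)\ge B^2\frac{|F'|^2}{|F|}-4B|\nabla B||F'|-|F||\Delta B^2|\ge\frac{B^2|F'|^2}{2|F|}-C_n|F||\nabla h|^21_W.$$
For $\rho<1$ let $y=\rho^2-|z|^2$. Green's formula reads
$$\int_{\rho\DD}\big(y\,\Delta(B^2|F|)+4B^2|F|\big)\,dA=2\rho\int_{\rho\TT}B^2|F|\,|dz|,$$
and the right side tends to $0$ as $\rho\to1$, by bounded convergence. Hence
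\begin{equation}\label{energy}
\int_{\rho\DD}B^2\Big(|F|+y\frac{|F'|^2}{|F|}\Big)dA\le C_nI+o(1).
\end{equation}
Next, $\partial(zy)=2y-\rho^2$ and $\int_{\rho\DD}\partial(zy\Psi)\,dA=0$, so
$$\rho^2\int_{\rho\DD}\Psi\,dA=\int_{\rho\DD}y\,(2\Psi+z\,\partial\Psi)\,dA.$$
Because $\partial\db h_l=0$,
$$|\Psi|+|\partial\Psi|\le C_a\big(B|F||\nabla h|+B|F'||\nabla h|+|F||\nabla h|^2\big)1_W.$$
The Cauchy--Schwarz inequality and \eqref{energy} now give $\rho^2|\int_{\rho\DD}\Psi\,dA|\le C_aI+o(1)$. Let $\rho\to1$.
\end{proof}

\section{PROOF OF THEOREM \ref{A}}\label{S4}

The plan is to represent $f(T)$ on each $\Gamma_j$ by a measure coming from the $j$-th set, and to use Lemma \ref{wolff} to control the cost of passing from one measure to another.

\begin{proof}[Proof of Theorem \ref{A}]
Let $U_1,\dots,U_n$ be the components of the complements. Each set $\Ch\setminus U_j$ is (complete) $K$-spectral, and these sets have the same intersection as the original ones. So we may assume that $r=n$ and $X_j=\Ch\setminus U_j$. After a M\"obius transformation, $\infty\in U_1$. We use induction on $n$, taking $\kappa_n$ nondecreasing. The case $n=1$ is trivial, as $K\ge1$.

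Let $f$ be a rational function with values in the $N\times N$ matrices $M_N$ and with $\|f\|<1$ on $\bigcap_jX_j$. For the first assertion of the theorem, $N=1$. The set where $\|f\|\ge1$, poles included, is a compact subset of $\bigcup_jU_j$. Exhaust each $U_j$ by smoothly bounded domains and perturb their boundaries slightly. This gives sets $E_j\subset U_j$ as in Section \ref{S3} whose interiors cover that compact set. Then $X_j\subset\Omega_j$, $\sigma(T)\subset\Omega$, and $f$ is holomorphic near $\overline\Omega$ with $\|f\|\le1$ there.

Suppose first that there is a neck, and use the coordinate $w$ in which it is $\{1<|w|<3\}$. Write $f=f_1+f_2$, where $f_1$ has its poles in $|w|\le1$ and vanishes at $w=\infty$, and $f_2$ has its poles in $|w|\ge3$. Cauchy's formula gives $\|f_1\|\le1$ for $|w|\ge2$, and then the maximum principle gives $\|f_2\|\le2$ for $|w|\le2$. Hence $\|f_1\|\le3$ on the intersection of those $X_j$ for which $E_j\subset\{|w|\le1\}$, and $\|f_2\|\le2$ on the intersection of the others. Each family has fewer than $n$ members, so $\|f(T)\|\le5\kappa_{n-1}K^3$.

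From now on, suppose that there is no neck. Fix unit vectors $x,y\in\C^N\otimes H$ and put $L(g)=\langle g(T)x,y\rangle$. By the Hahn--Banach theorem, $L$ is represented on $H^\infty(\Omega_j,M_N)$ by an $M_N$-valued measure on $X_j$ whose total variation, in the trace norm, is at most $K$. Sweep this measure to $\partial\Omega_j$ by means of the Poisson kernel. We obtain a measure $\mu_j$ with smooth density such that
\begin{equation}\label{mu}
\|\mu_j\|\le K,\qquad L(g)=\int_{\partial\Omega_j}\tr(g\,d\mu_j)\quad\text{for }g\in H^\infty(\Omega_j,M_N).
\end{equation}
Its Cauchy transform $\hat\mu_j(\zeta)=\int(z-\zeta)^{-1}d\mu_j(z)$ extends continuously to $\partial\Omega_j$ from either side. Thus the scalar function
$$F_j(\zeta)=\tr\big(f(\zeta)\hat\mu_j(\zeta)\big),\qquad\zeta\in\Omega,$$
is holomorphic on $\Omega$ and continuous up to the boundary.

For finite $\zeta$ in the interior of $E_j$ and $A\in M_N$, \eqref{mu} gives $\tr(A\hat\mu_j(\zeta))=\langle(A\otimes(T-\zeta)^{-1})x,y\rangle$. The Riesz--Dunford formula over $\partial\Omega$ and the Plemelj jump formula on each $\Gamma_j$ therefore yield
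\begin{equation}\label{jump}
L(f)=\sum_j\int_{\Gamma_j}\tr(f\,d\mu_j)-\frac1{2\pi i}\sum_j\int_{\Gamma_j}F_j\,d\zeta.
\end{equation}
The first sum has modulus at most $nK$.

To treat the second, fix $\beta_1,\dots,\beta_n\in C^\infty(\R^n)$ that sum to $1$ on the simplex $\{t_j\ge0,\ \sum t_j=1\}$, with $\beta_j$ supported in $\{t_j\ge1/(2n)\}$. Put $\chi_j=\beta_j(h)$. On $\Gamma_j\setminus\Sigma$ we have $\chi_j=1$ and $\chi_i=0$ for $i\ne j$. Apply Stokes' theorem to the bounded function $\sum_j\chi_jF_j$, first removing small disks around the corners. Since $\sum_i\chi_i=1$ and $\sum_j\db\chi_j=0$, we get
$$\frac1{2\pi i}\sum_j\int_{\Gamma_j}F_j\,d\zeta=\frac1\pi\sum_j\int_\Omega F_j\,\db\chi_j\,dA=\frac1\pi\sum_{i\ne j}\int_\Omega(F_j-F_i)\,\chi_i\,\db\chi_j\,dA.$$
Here $\chi_i\db\chi_j=\sum_l(\beta_i\,\partial_{t_l}\beta_j)(h)\,\db h_l$. Lemmas \ref{wolff} and \ref{radius} now turn \eqref{jump} into
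\begin{equation}\label{reduced}
|L(f)|\le nK+C_n\sum_{i\ne j}\int_{W_{ij}}|F_j-F_i|\,d(\zeta)\,|\nabla h|^2\,dA(\zeta).
\end{equation}

It remains to estimate $F_j-F_i$. By Lemma \ref{carleson}, we may apply Lemma \ref{jones} to $\Omega_j$ and $m_j/(32\pi)$. Call the resulting functions $k_{j,\zeta}$, let $k_{j,\zeta}(T)$ act diagonally on $\C^N\otimes H$, and put
$$\Theta_j(\zeta)=\int_{\partial\Omega_j}|k_{j,\zeta}|^2\,d|\mu_j|+K\,\|k_{j,\zeta}(T)x\|\,\|k_{j,\zeta}(T)^*y\|.$$
The last inequality in \eqref{k1} passes to almost every boundary point by Fatou's lemma. Together with \eqref{k2}, it gives
\begin{equation}\label{theta}
\int\Theta_j\,dm_j\le CK^3.
\end{equation}

Fix $\zeta\in\Omega$, abbreviate $k_j=k_{j,\zeta}$, and let
$$q_j(z)=\frac{1-k_j(z)^2}{z-\zeta}.$$
This function is holomorphic on $\Omega_j$. It is bounded by $C/d(\zeta)$ outside $D(\zeta,d(\zeta)/2)$, and hence on all of $\Omega_j$ by the maximum principle. So $\|q_j(T)\|\le CK/d(\zeta)$. By \eqref{mu},
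$$F_j(\zeta)=\int_{\partial\Omega_j}\frac{k_j(z)^2}{z-\zeta}\,\tr\big(f(\zeta)\,d\mu_j(z)\big)+L\big(f(\zeta)q_j\big),$$
and $|z-\zeta|\ge d(\zeta)$ in this integral. On $\Omega$ we have the identity
\begin{equation}\label{key}
q_j-q_i=k_i^2\,q_j-k_j^2\,q_i.
\end{equation}
Since $\sigma(T)\subset\Omega$, we may substitute $T$ into it. Moreover,
$$\big|L(f(\zeta)k_i^2q_j)\big|=\big|\big\langle(f(\zeta)\otimes q_j(T))\,k_i(T)x,\,k_i(T)^*y\big\rangle\big|\le\frac{C\,\Theta_i(\zeta)}{d(\zeta)},$$
and likewise with $i$ and $j$ interchanged. Altogether,
$$d(\zeta)\,|F_j(\zeta)-F_i(\zeta)|\le C\big(\Theta_i(\zeta)+\Theta_j(\zeta)\big).$$
On $W_{ij}$, the measure $|\nabla h|^2dA$ is dominated by both $16n^2m_i$ and $16n^2m_j$. Hence \eqref{reduced} and \eqref{theta} give $|L(f)|\le C_nK^3$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $S\subset\Omega$ be finite, and take $\rho<1$ so large that $S$ lies in each of the closed Jordan domains $X_j=\{|\varphi_j|\le\rho\}$. The map $F\mapsto F(\varphi_1,\dots,\varphi_n)|_S$ sends the polydisk algebra of $\rho\overline\DD{}^n$ onto $\C^S$. Give $\C^S$ the quotient norm. By Cole's theorem \cite[\S50]{BD}, every quotient of a uniform algebra has a unital isometric representation on a Hilbert space. Let $T$ represent $z|_S$.

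If $g$ is rational with poles off $X_j$, then $g|_S$ is the image of $g(\varphi_j^{-1}(w_j))$. So each $X_j$ is spectral for $T$. Since $f$ is holomorphic near $\bigcap_jX_j$, Theorem \ref{A} shows that $f|_S$ has quotient norm at most $\kappa_n\|f\|_\infty$. Let $\rho\to1$, let $S$ increase to a dense subset of $\Omega$, and apply Montel's theorem.
\end{proof}

\begin{remark}
The intersection theorem of \cite{DEY} rests on decompositions $f=\sum_jf_j$ with $f_j\in H^\infty(\Omega_j)$, studied by Havin, Nersessian and Ortega-Cerd\`a \cite{HN,HNO}. Related methods give extension theorems for curves in the polydisk under smoothness and transversality hypotheses \cite{DEY2}. Such decompositions need not exist when the boundaries are tangent. The identity \eqref{key} avoids them by using products as well as sums.
\end{remark}

\begin{remark}
The constant $2$ for the annulus does not persist for general pairs: $\kappa_2\ge1+\sqrt2$. Indeed, let
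$$T=\begin{bmatrix}1&b\\0&-1\end{bmatrix},\qquad0<b<2,$$
and let $\varphi_\pm$ map $\C\setminus\pm i[0,\infty)$ conformally onto $\DD$, with $\varphi_\pm(1)=0$. Then $|\varphi_\pm(-1)|^2=1/2$, so $\|\varphi_\pm(T)\|^2=1/2+b^2/8<1$. The sets $\{|\varphi_\pm|\le\rho\}$ are therefore spectral for $\rho$ near $1$. The function $f(z)=\operatorname{sgn}\re z$ is holomorphic near their intersection, and $\|f(T)\|=\|T\|\to1+\sqrt2$ as $b\to2$.
\end{remark}

\section{THE SPACE $\HH_\vartheta$}

The counterexample uses a Hilbert space on which bounded martingales are good multipliers, while an oscillating deterministic sequence is not.

Fix a finite probability space whose points have positive mass, with a filtration $(\mathcal F_t)_{t=1}^n$ and conditional expectations $\EE_t$. Let $\HH$ be the space of complex adapted processes $u=(u_t)_{t=1}^n$. With the convention $u_t=0$ for integers $t\le0$, define
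$$\|u\|_0^2=\EE\sum_t|u_t|^2,\qquad\|u\|_1^2=\EE\sum_{-\infty<s<t\le n}\frac{|u_t-u_s|^2}{(t-s)^{3/2}}.$$
Write $\|u\|_1^2=\langle Au,u\rangle_0$, where $A$ is positive and invertible. For $0\le\vartheta\le1$, let $\HH_\vartheta$ be $\HH$ with the norm $\|u\|_\vartheta=\|A^{\vartheta/2}u\|_0$. An adapted $M_N$-valued process $f$ acts on $\C^N\otimes\HH_\vartheta$ by $(M_fu)_t=f_tu_t$.

\begin{proposition}\label{mult}
There is an absolute constant $C_0$ such that, if $\|f_t\|\le1$ for all $t$ and $\|\EE_tf_{t+1}-f_t\|\le1/n$ for $t<n$, then $\|M_f\|\le C_0^\vartheta$ on $\C^N\otimes\HH_\vartheta$.
\end{proposition}

\begin{proof}
We begin with a discrete fractional Hardy inequality, proved by averaging as in Dyda \cite{Dy}. For a finitely supported sequence $(v_a)_{a\ge1}$ in a normed space,
\begin{equation}\label{hardy}
S:=\sum_a\frac{|v_a|^2}{a^{1/2}}\le C\sum_{a<b}\frac{|v_b-v_a|^2}{(b-a)^{3/2}}.
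\end{equation}
Indeed, let $B=128$ and average $|v_a|^2\le2|v_b-v_a|^2+2|v_b|^2$ over $Ba<b\le2Ba$. For such pairs $a^{-3/2}\le(2B)^{3/2}b^{-3/2}$, and each $b$ occurs with fewer than $b/B$ values of $a$. So the terms $|v_b|^2$ contribute at most $2^{5/2}B^{-1/2}S=S/2$, and \eqref{hardy} follows.

The proposition is clear for $\vartheta=0$. By the three lines theorem applied to $A^{z/2}M_fA^{-z/2}$, it suffices to prove it for $\vartheta=1$. Since $f_tu_t-f_su_s=f_t(u_t-u_s)+(f_t-f_s)u_s$, we must show that
$$Q:=\EE\sum_{1\le s<t\le n}\frac{|(f_t-f_s)u_s|^2}{(t-s)^{3/2}}\le C\|u\|_1^2.$$
For $2\le k\le n$ put $d_k=f_k-\EE_{k-1}f_k$, and define a random norm on $\C^N$ by $|v|_k^2=|d_kv|^2+|v|^2/n$. The matrix $f_t-f_s$ differs from $\sum_{s<k\le t}d_k$ by at most $(t-s)/n$ in norm. In particular, this sum has norm at most $3$. If $v$ is $\mathcal F_s$-measurable, then the vectors $d_kv$, $k>s$, are orthogonal in $L^2$. Hence
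\begin{equation}\label{orth}
\EE|(f_t-f_s)v|^2\le2\,\EE\sum_{s<k\le t}|v|_k^2,\qquad\EE\sum_{s<k\le n}|v|_k^2\le10\,\EE|v|^2.
\end{equation}
Use the first inequality with $v=u_s$, together with $\sum_{t\ge k}(t-s)^{-3/2}\le3(k-s)^{-1/2}$. Then apply \eqref{hardy}, at each sample point, to $v_a=u_{k-a}$ in the norm $|\cdot|_k$. We obtain
$$Q\le6\,\EE\sum_k\sum_{s<k}\frac{|u_s|_k^2}{(k-s)^{1/2}}\le C\,\EE\sum_k\sum_{s<t<k}\frac{|u_t-u_s|_k^2}{(t-s)^{3/2}}.$$
The vector $u_t-u_s$ is $\mathcal F_t$-measurable, and it is zero if $t\le0$. So the second inequality in \eqref{orth} bounds the right side by $10C\|u\|_1^2$.
\end{proof}

\begin{proposition}\label{clock}
Let $n=ML$ with integers $M\ge1$ and $L\ge2$, and let $e_t=e^{2\pi it/L}$. If $f$ is a scalar adapted process with $|\EE f_t-e_t|\le1/2$ for $1\le t\le n$, then $\|M_f\|\ge\frac12(M/36)^{\vartheta/4}$ on $\HH_\vartheta$.
\end{proposition}

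\begin{proof}
Let $\mathbf1$ be the process equal to $1$ for $1\le t\le n$. Then $\|\mathbf1\|_0^2=n$ and $\|\mathbf1\|_1^2\le3\sum_{t=1}^nt^{-1/2}\le6\sqrt n$. Split $\{1,\dots,n\}$ into $M$ intervals $I$ of length $L$. Since $e$ has mean zero on each of them, subtracting the mean of $u$ on each interval gives
$$|\langle u,e\rangle_0|^2\le\frac nL\,\EE\sum_I\sum_{s,t\in I,\ s<t}|u_t-u_s|^2\le n\sqrt L\,\|u\|_1^2.$$
Thus $\|A^{-1/2}e\|_0^2\le n\sqrt L$, while $\|e\|_0^2=n$. By the spectral theorem and H\"older's inequality,
$$\|\mathbf1\|_\vartheta^2\le n(36/n)^{\vartheta/2},\qquad\|A^{-\vartheta/2}e\|_0^2\le nL^{\vartheta/2}.$$
Therefore $n/2\le|\langle M_f\mathbf1,e\rangle_0|\le\|M_f\|\,n\,(36/M)^{\vartheta/4}$.
\end{proof}

\begin{remark}
Martingales were used by Pisier \cite{Pi1} in his solution of the Halmos problem. He also showed \cite{Pi2} that two commuting operators, each similar to a contraction, can have a product that is not polynomially bounded. Theorem \ref{B} exhibits a failure of the same kind for two functional calculi of a single operator, by a different construction.
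\end{remark}

\section{PROOF OF THEOREM \ref{B}}\label{S6}

We will construct a random walk in the plane along which functions bounded on either one of our two sets are almost martingales, while some function bounded on the intersection follows $e_t$. The first lemma describes one step of the walk. Call $(U_+,U_-)$ a \emph{pair of hole systems} if $U_+$ and $U_-$ are finite unions of bounded Jordan domains, and all these domains have pairwise disjoint closures.

\begin{lemma}\label{step}
Let $0<\gamma<1$. There exist a pair of hole systems $(U_+,U_-)$ with closures in $\DD$, distinct points $x_1,\dots,x_m$ on a circle $|z|=R\ge2$, weights $p_j>0$ with sum $1$, and an integer $L\ge2$, such that the following hold with $\delta=2\pi/L$.
\begin{enumerate}
\item[(i)] For either sign, every rational function $f$ with $|f|\le1$ on $\Ch\setminus U_\pm$ satisfies
$$\Big|\sum_jp_jf(x_j)-f(\infty)\Big|\le\gamma\delta.$$
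\item[(ii)] There is a rational function $g$ with $|g|\le1$ on $\Ch\setminus(U_+\cup U_-)$ and
$$g(\infty)=0,\qquad\sum_jp_jg(x_j)=\delta,\qquad\max_j|g(x_j)|^2\le\gamma\delta.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=\gamma/28$. Place many parallel segments of length $1$ in $\DD$, and surround them by disjoint open rectangles contained in $\DD$. By Hilbert's lemniscate theorem \cite[Theorem 5.5.8]{Ra}, there is a polynomial $\varphi$ with $|\varphi|<1$ on the segments and $|\varphi|>1$ off the rectangles. After multiplying it by a constant close to $1$, we may assume that $\Lambda=\{|\varphi|=1\}\subset\DD$ contains no critical point of $\varphi$. Write the length of $\Lambda$ as $2\pi\ell$. Each rectangle contributes at least $2$ to it, so we may arrange that $\ell\ge\theta^{-2}$.

Every bounded component of $\C\setminus\Lambda$ contains a zero of $\varphi$. By the Hartogs--Rosenthal and Runge theorems, the functions $Q/\varphi^k$, with $Q$ a polynomial, are therefore dense in $C(\Lambda)$. Orient $\Lambda$ as the boundary of $\{|\varphi|<1\}$, and let $\tau$ be its unit tangent. Approximating $i\bar\tau/2$ and normalizing, we find $u=Q/\varphi^k$ with
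$$|u|<1\text{ on }\Lambda,\qquad\frac1{2\pi i}\int_\TT u\,dz=\frac1{2\pi i}\int_\Lambda u\,dz=\frac\ell2.$$

For a large integer $d$, put
$$P=\varphi^d,\qquad U_\pm=\{|P\mp1|<\theta\},\qquad g=\frac{\theta uP}{P^2-1}=\frac{\theta u}2\Big(\frac1{P-1}+\frac1{P+1}\Big).$$
As $d\to\infty$, the sets $\overline{U_\pm}$ lie in shrinking neighborhoods of $\Lambda$. So for large $d$ they lie in $\DD$, contain no critical point of $P$, and satisfy $|u|\le1$ on them. In particular, $(U_+,U_-)$ is a pair of hole systems. For large $d$ we also have $g(\infty)=0$, and all poles of $g$ lie in $U_+\cup U_-$. The maximum principle gives $|g|\le1$ off $U_+\cup U_-$.

Uniformly for $|w\mp1|=\theta$, convergence of Riemann sums gives
$$\sum_{P(z)=w}\frac1{|P'(z)|}=\frac{|w|^{1/d}}{|w|}\cdot\frac1d\sum_{\xi^d=w}\ \sum_{\varphi(z)=\xi}\frac1{|\varphi'(z)|}\xrightarrow{d\to\infty}\frac\ell{|w|}.$$
Hence $\partial U_\pm$ has length at most $4\pi\theta\ell$ for large $d$. Define $\lambda(f)=\frac1{2\pi i}\int_\TT fP\,dz$. If $f$ is as in (i), then
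\begin{equation}\label{small}
|\lambda(f)|=\Big|\frac1{2\pi i}\int_{\partial U_\pm}f\,(P\mp1)\,dz\pm\frac1{2\pi i}\int_\TT f\,dz\Big|\le2\theta^2\ell+1\le3\theta^2\ell.
\end{equation}
On the other hand, $gP=\theta u+\theta u/(P^2-1)$. For large $d$, the last term is holomorphic outside $\DD$ and is $O(z^{-2})$ at infinity. So
\begin{equation}\label{large}
\lambda(g)=\theta\ell/2.
\end{equation}

We now turn $\lambda$ into a perturbation of a probability measure. Fix $R\ge2$, independent of $d$, so large that the minimum $a$ and the maximum $b$ of $|\varphi|$ on $R\TT$ satisfy $1<b<a^2$. Let $\eta=1/(4Rb^d)$. The function $\omega(z)=1+2\eta\re(zP(z))$ is positive on $R\TT$. Comparing Fourier coefficients, we see that
\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}(f\omega)(Re^{it})\,dt=f(\infty)+\eta\lambda(f)
\end{equation}
for every $f$ holomorphic near $\Ch\setminus\DD$. Put $\delta_0=\eta\theta\ell/2$. As $d\to\infty$, we have $\delta_0\to0$ and $\max_{R\TT}|g|^2=O(a^{-2d})=o(\delta_0)$. Fix $d$ so large that all of the above holds, $\delta_0\le1$, and $|g|^2\le\theta\delta_0$ on $R\TT$.

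Let $x_j=Re^{2\pi ij/m}$ and $p_j=\omega(x_j)/m$. If $m>\deg P+1$, then $\sum_jp_j=1$. The functions $f$ bounded by $1$ on $\Ch\setminus\DD$ are equicontinuous on $R\TT$. So for large $m$, the sum $\sum_jp_jf(x_j)$ differs from \eqref{mean} by at most $\theta\delta_0$ for all of them. By \eqref{small}, the left side in (i) is then at most $7\theta\delta_0$. By \eqref{large}, $|\sum_jp_jg(x_j)|\ge\delta_0/2$. Choose $L$ with $\delta_0/4\le\delta\le\delta_0/2$, and multiply $g$ by a constant of modulus at most $1$ so that $\sum_jp_jg(x_j)=\delta$. Since $7\theta\delta_0\le\gamma\delta$, both (i) and (ii) follow.
\end{proof}

Next, we place a small copy of this configuration at each $x_j$ and iterate.

\begin{lemma}\label{tree}
Let $M\ge1$ be an integer and $0<\vartheta\le1$. There are a matrix $T$, a closed disk $\Delta$, and a pair of hole systems $(V_+,V_-)$ with closures in the interior of $\Delta$, such that $\Delta\setminus V_+$ and $\Delta\setminus V_-$ are complete $C_0^\vartheta$-spectral for $T$. Moreover, there is a function $F$, holomorphic near $\Ch\setminus(V_+\cup V_-)$ and bounded by $e^4$ on this set, with $\|F(T)\|\ge\frac12(M/36)^{\vartheta/4}$.
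\end{lemma}

\begin{proof}
Apply Lemma \ref{step} with $\gamma=10^{-6}/M$, and let $n=ML$. Then
\begin{equation}\label{budget}
n\gamma\delta=2\pi\cdot10^{-6}.
\end{equation}
These data are now fixed. The symbols $O(\cdot)$ below refer to a parameter $s\to0^+$, with constants that may depend on the fixed data.

Put $S_j(z)=x_j+s^2z$. For a word $\alpha=j_1\dots j_t$ of length $|\alpha|=t\le n$, put $S_\alpha=S_{j_1}\circ\dots\circ S_{j_t}$, the empty word giving the identity. Fix $0<c<1/2$ such that the closed disks $\overline{D(x_j,c)}$ are disjoint, and define
$$\Delta=\overline{D(0,c/s^2)},\qquad V_\pm=\bigcup_{|\alpha|<n}S_\alpha(U_\pm),\qquad z_\alpha=S_\alpha(1/s).$$
For small $s$, the disks $S_j(\Delta)=\overline{D(x_j,c)}$ lie in $D(0,2R)\subset\Delta$, and they are disjoint from each other and from $\overline\DD$. Consequently $S_\beta(\overline\DD)$ misses $S_\alpha(\Delta)$ unless $\alpha$ is a prefix of $\beta$. It follows that $(V_+,V_-)$ is a pair of hole systems, that
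\begin{equation}\label{local}
\Delta\cap S_\alpha^{-1}(V_\pm)\subset U_\pm\cup\bigcup_jD(x_j,2Rs^2),
\end{equation}
and that every $z_\alpha$ lies in $\Delta\setminus(V_+\cup V_-)$.

Choose letters $j_1,\dots,j_n$ independently with law $(p_j)$. Let $\mathcal F_t$ be generated by the first $t$ letters, and put $Z_t=z_{j_1\dots j_t}$. Let $T=M_Z$ on $\HH_\vartheta$. It is diagonalizable, its eigenvalues are among the $z_\alpha$, and $f(T)=M_{f(Z)}$.

\emph{The two sets are complete $C_0^\vartheta$-spectral.} Let $f$ be a scalar rational function with $|f|\le1$ on $\Delta\setminus V_\pm$, and let $|\alpha|<n$. By \eqref{local}, partial fractions give
$$f\circ S_\alpha=f_0+f_\infty+\sum_jf_j.$$
Here $f_0$ has its poles in $U_\pm$; $f_j$ has its poles in $D(x_j,2Rs^2)$ and vanishes at $\infty$; and $f_\infty$ has its poles off $\Delta$ and vanishes at $0$. Cauchy's formula on the boundary circles shows that $f_j=O(s)$ for $|z-x_j|\ge s$, and that $f_\infty=O(s)$ for $|z|\le1/s$, uniformly in $f$. Hence $|f_0|\le1+O(s)$ on $\partial U_\pm$, and so on $\Ch\setminus U_\pm$. Since $z_{\alpha j}=S_\alpha(x_j+s)$, we obtain
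$$f(z_\alpha)=f_0(\infty)+O(s),\qquad f(z_{\alpha j})=f_0(x_j)+O(s).$$
By Lemma \ref{step}(i) and \eqref{budget},
$$\Big|\sum_jp_jf(z_{\alpha j})-f(z_\alpha)\Big|\le\gamma\delta+O(s)\le\frac1n$$
once $s$ is small. Testing against pairs of unit vectors gives the same inequality, in norm, for matrix-valued $f$. Proposition \ref{mult} now yields $\|f(T)\|\le C_0^\vartheta$.

\emph{The function $F$.} Define numbers $Y(\alpha)$ recursively, starting from $Y=0$ at the empty word. Call $\alpha$ \emph{active} if $|\alpha|<n$ and $|\im Y(\alpha)|\le1$. Put $Y(\alpha j)=Y(\alpha)+g(x_j)$ if $\alpha$ is active, and $Y(\alpha j)=Y(\alpha)$ otherwise. Then $|\im Y|\le2$ for all words. Let
$$G=\sum_{\alpha\text{ active}}g\circ S_\alpha^{-1},\qquad F=e^{iG}.$$
The disks $B_\alpha=S_\alpha(\overline{D(0,1/s)})$ form a tree: the disks $B_{\alpha j}=S_\alpha(\overline{D(x_j,s)})$ are disjoint and lie in $B_\alpha$. Given $z\notin V_+\cup V_-$, let $\beta$ be the longest word with $z\in B_\beta$, or the empty word if there is none. If $\alpha j$ is a prefix of $\beta$, then $g(S_\alpha^{-1}z)=g(x_j)+O(s)$. If $\alpha$ is not a prefix of $\beta$, then $|S_\alpha^{-1}z|>1/s$, so $g(S_\alpha^{-1}z)=O(s)$. Therefore
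$$G(z)=Y(\beta)+1_{\{\beta\text{ active}\}}\,g(S_\beta^{-1}z)+O(s).$$
The middle term has modulus at most $1$, so $|F|\le e^4$ off $V_+\cup V_-$ for small $s$. At $z=z_\beta$ the middle term is $O(s)$, so $F(z_\beta)=e^{iY(\beta)}+O(s)$.

The variables $g(x_{j_t})$ are independent, with mean $\delta$ and variance at most $\gamma\delta$. By Kolmogorov's maximal inequality and \eqref{budget}, with probability at least $1-10^{-3}$ we have
$$\big|g(x_{j_1})+\dots+g(x_{j_t})-t\delta\big|\le1/10\qquad(1\le t\le n).$$
On this event, all proper prefixes of $j_1\dots j_n$ are active. So $|F(Z_t)-e^{it\delta}|\le1/5$ there, for all $t$ and small $s$. Hence
$$|\EE F(Z_t)-e^{2\pi it/L}|\le1/5+10^{-3}(e^4+1)<1/2,$$
and Proposition \ref{clock} gives the lower bound for $\|F(T)\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose $0<\vartheta\le1$ with $C_0^{2\vartheta}\le1+\varepsilon$. For each $M\ge1$, take $T_M$, $\Delta_M$, $V^M_\pm$ and $F_M$ from Lemma \ref{tree}. After an affine change of variable, $\Delta_M=\overline{D(2^{-M},2^{-M-2})}$. These disks are disjoint. Define
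$$T=\bigoplus_{M\ge1}T_M,\qquad X_+=\overline\DD\setminus\bigcup_MV_+^M,\qquad X_-=2\overline\DD\setminus\bigcup_MV_-^M.$$
The sets $X_\pm$ are compact, and their boundaries meet only at $0$. Since $\|T_M\|\le C_0^\vartheta2^{1-M}$, the operator $T$ is compact, and $\sigma(T)=\{0\}\cup\bigcup_M\sigma(T_M)\subset X_\pm$. Since $X_\pm\supset\Delta_M\setminus V^M_\pm$ for every $M$, both sets are complete $C_0^\vartheta$-spectral for $T$.

Each $F_M$ is holomorphic near $X_+\cap X_-$ and bounded by $e^4$ on it, whereas
$$\|F_M(T)\|\ge\|F_M(T_M)\|\ge\tfrac12(M/36)^{\vartheta/4}\xrightarrow{M\to\infty}\infty.$$
So $X_+\cap X_-$ is not $K$-spectral for any $K$, either for $T$ or for an operator similar to $T$. Finally, use Paulsen's theorem to replace $T$ by an operator $STS^{-1}$, with $\|S\|\|S^{-1}\|\le C_0^\vartheta$, for which $X_+$ is a complete spectral set. The set $X_-$ is complete $C_0^{2\vartheta}$-spectral for this operator.
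\end{proof}

\begin{remark}
Lemma \ref{tree} shows that the constants $\kappa_n$ in Theorem \ref{A} cannot be chosen bounded. Our construction does not reach $\varepsilon=0$, and we do not know whether two infinitely connected sets that are both spectral must have a $K$-spectral intersection. A positive answer with an absolute constant, applied to nilpotent $2\times2$ matrices, would already contain Tolsa's inequality $\gamma(E\cup E')\le C(\gamma(E)+\gamma(E'))$ for the analytic capacity $\gamma$ of compact sets \cite{To}.
\end{remark}

\end{document}
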